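\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\M}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\negl}{\mathrm{negl}}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Sharp Detection Thresholds for Random Geometric Graphs\\ with Log-Concave or Anisotropic Latent Points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Draw $n$ points from a distribution $\mu$ on $\R^d$ and join the pairs whose inner product is large, so that the edge density is $p$. When $\mu$ is uniform on the sphere, this graph stops being distinguishable from $G(n,p)$ at $d\asymp(nh(p))^3$, where $h$ is the binary entropy. We determine the threshold without rotational symmetry, for all $1/n\le p\le1/2$ and with no logarithmic loss, provided the (effective) dimension is at least a small power of $n$. For every isotropic log-concave $\mu$, the threshold is decided by signed triangles and signed wedges. In particular, all convex bodies in isotropic position share the threshold $(nh(p))^3$ when $p\ge n^{-3/4+\epsilon}$, and the exponent $3/4$ is optimal. For Gaussian points with arbitrary covariance, the threshold is given by two effective dimensions; it was previously known only for constant $p$.

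Both results come from one inequality, valid on any latent space: if common neighborhoods have concentrated measure, then the KL divergence from $G(n,p)$ is controlled by finitely many signed subgraph counts. We prove it by analyzing the posterior of the latent points one vertex at a time.
\end{abstract}

\tableofcontents

\section{Introduction}

Many network models attach a hidden position to each vertex and let the positions decide which edges appear. When the positions have many coordinates, the dependence between edges fades, and eventually the graph cannot be told apart from one with independent edges. This paper asks how that transition depends on the distribution of the positions.

Let $x_1,\dots,x_n$ be independent samples from a distribution $\mu$ on $\R^d$. The random geometric graph (RGG) joins $i$ and $j$ when $\langle x_i,x_j\rangle$ exceeds a fixed level, chosen to make the edge probability equal to $p$. Throughout, $1/n\le p\le1/2$. Write $P$ for the law of this graph and $Q$ for the law of $G(n,p)$. Geometry is detectable if $\TV(P,Q)\to1$ and undetectable if $\TV(P,Q)\to0$.

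The sphere is by now well understood. Its threshold is $d\asymp(nh(p))^3$, where $h(p)\asymp p\log(1/p)$ is the binary entropy. This was proved for constant $p$ in \cite{BDER16}. After progress in \cite{BBN20,LMSY22}, Du, Mao, Sun, Wu and Xu proved it for $p\gtrsim n^{-2/3}/\log n$ \cite{DMSWX26a} and then for all polynomial average degrees \cite{DMSWX26b}; see also \cite{HMS26}. Other connection functions are studied in \cite{MWX26,Luo26,HL26}.

Whether the threshold persists for other $\mu$ is the question of \emph{source universality}, in the terminology of \cite{MWX26}. To our knowledge, the best results are as follows.
\begin{itemize}
\item \emph{Independent coordinates.} Bubeck and Ganguly \cite{BG18} proved undetectability for i.i.d.\ log-concave coordinates when $d\gg n^3$, up to logarithmic factors; see \cite{MWX26} for subgaussian coordinates. Bubeck and Ganguly left open the case of log-concave points with dependent coordinates. On the discrete cube, the best known condition is $d\gg\max(n^3p^2,n)$, up to logarithmic factors \cite{BB25}.
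\item \emph{Isotropic Gaussians.} Bangachev and Bresler \cite{BB24} found that signed wedges (paths with two edges) outperform signed triangles in very sparse graphs. They located the threshold for low-degree tests at $\max(n^3p^3,n^{3/2}p)$, on the polynomial scale.
\item \emph{Anisotropic Gaussians.} For $\mu=N(0,\Sigma)$, put
\[
d_3=\frac{(\tr\Sigma^2)^3}{(\tr\Sigma^3)^2},\qquad d_4=\frac{(\tr\Sigma^2)^2}{\tr\Sigma^4}.
\]
For constant $p$, Eldan and Mikulincer \cite{EM20} proved detectability when $d_3\ll n^3$ and undetectability when $d_4\gg n^3$. Brennan, Bresler and Huang \cite{BBH24} showed that $d_3\asymp n^3$ is the threshold, again for constant $p$.
\end{itemize}

We settle the log-concave and the anisotropic Gaussian problems at all densities. Let $p(x)$ be the probability that a vertex at position $x$ is adjacent to a fresh vertex, and let $\Delta=\Var(p(x_1)/p)$.

\begin{theorem}[Log-concave points]\label{thm:lc}
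Fix $\epsilon>0$. Let $\mu$ be any log-concave distribution on $\R^d$ with mean zero and identity covariance, where $d\ge n^\epsilon$.
\begin{itemize}
\item If $d\gg(nh(p))^3$ and $n^{3/2}p\Delta\to0$, then $\KL(P\|Q)\to0$.
\item If $d\ll(nh(p))^3$ or $n^{3/2}p\Delta\to\infty$, then $\TV(P,Q)\to1$.
\end{itemize}
Moreover $\Delta\le d^{-1+o(1)}$. Hence for $p\ge n^{-3/4+\epsilon}$ the threshold is $d\asymp(nh(p))^3$ for every such $\mu$.
\end{theorem}

\begin{theorem}[Anisotropic Gaussian points]\label{thm:gauss}
Let $\mu=N(0,\Sigma)$ with arbitrary $\Sigma\neq0$.
\begin{itemize}
\item If $d_3\gg(nh(p))^3$ and $d_4\gg n^{3/2}p\log^2(1/p)$, then $\TV(P,Q)\to0$.
\item If $d_3\ll(nh(p))^3$ or $d_4\ll n^{3/2}p\log^2(1/p)$, then $\TV(P,Q)\to1$, provided $d_4\ge n^\epsilon$ for some fixed $\epsilon>0$.
\end{itemize}
\end{theorem}

For constant $p$, Theorem~\ref{thm:lc} answers the graph form of the question in \cite{BG18}. For $\Sigma=I_d$, Theorem~\ref{thm:gauss} gives the threshold $\max\{(nh(p))^3,\,n^{3/2}p\log^2(1/p)\}$. So the low-degree threshold of \cite{BB24} is also the statistical one, and the exponent $3/4$ in Theorem~\ref{thm:lc} cannot be improved.

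Both theorems rest on Theorem~\ref{thm:kl}, a KL bound for arbitrary latent spaces and kernels. The available bound at that level of generality \cite{LR23} reveals the latent points and is known to be loose. Improving it was raised as a problem in \cite[Section 8.1]{BB25}.

\subsection{Notations}
Limits are taken as $n\to\infty$, and $C,c$ denote positive constants. For a graph $H$, we write $v(H)$ and $e(H)$ for its numbers of vertices and edges. The triangle is $\triangle$ and the wedge is $\wedge$. We put $b=\sqrt{\log(1/p)}$, so that $h(p)\asymp pb^2$. The standard Gaussian density, in any dimension, is $\varphi$, and $\bar\Phi$ is the Gaussian tail function.

Each argument has a large parameter $N\ge n^{c}$, which is $n$ unless stated otherwise. A quantity is \emph{polynomially bounded} if it is $N^{O(1)}$, and \emph{negligible}, written $\negl$, if it is $N^{-\omega(1)}$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. We write $X\prec a$ or $X=O_\prec(a)$ if $\|X\|_{L^m}\le N^{o(1)}a$ for every fixed $m$. When $1/a$ and all moments of $X$ are polynomially bounded, this is equivalent to having $|X|\le N^{c}a$ w.o.p.\ for every fixed $c>0$.

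\section{Proof of Theorems~\ref{thm:lc} and~\ref{thm:gauss}}

The argument has three parts.
\begin{itemize}
\item Section~\ref{sec:kl} bounds the KL divergence by \textbf{finitely many subgraph densities}. Following \cite{MWX26,DMSWX26a}, we apply the chain rule without revealing the latent points, which leads to posterior means of local interaction functions. We bound these by a \textbf{recursion} that removes one vertex at a time.
\item Section~\ref{sec:local} estimates the interaction functions and subgraph densities. For log-concave $\mu$ there is no formula to expand. We use instead the \textbf{transportation principle} behind \cite{DMSWX26a}: an observation carrying little information cannot move the mean of a well-concentrated vector.
\item Section~\ref{sec:finish} adds a test and assembles the proofs.
\end{itemize}

\subsection{KL bound on a general latent space}\label{sec:kl}

Let $x_1,\dots,x_n$ be i.i.d.\ from any probability space $(\Omega,\mu)$. Given these points, each pair $e=\{i,j\}$ is an edge ($A_e=1$) independently with probability $K_e(x_i,x_j)$, where $K_e:\Omega^2\to[0,1]$ is symmetric. The main case is a single kernel; dependence on $e$ is needed once, for Theorem~\ref{thm:gauss}. We assume that $p_e=\E K_e$ lies in $[2p/3,4p/3]$. Let $P$ be the law of the graph and $Q$ the product measure with marginals $p_e$. Define
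\[
\kappa_e=\frac{K_e}{p_e}-1,\qquad \chi_e=\frac{A_e-p_e}{1-p_e},\qquad q_e=\frac{p_e}{1-p_e}\asymp p .
\]
Given the points, the likelihood ratio of $A_e$ is $1+\chi_e\kappa_e(x_i,x_j)$. Under $Q$, the variable $\chi_e\in\{1,-q_e\}$ has mean $0$ and variance $q_e$.

We write $\eta_k$ for any of the \textbf{local interaction functions}
\[
\eta_k(x_1,\dots,x_k)=\E_{y\sim\mu}\prod_{i=1}^k\kappa_{e_i}(y,x_i),
\]
and estimates on $\eta_k$ are meant uniformly in $e_1,\dots,e_k$, with repetitions allowed. These functions measure the relative deviations of degrees, codegrees and higher common neighborhoods from their Erd\H os--R\'enyi values. For a graph $H$, set
\[
t(H)=\max\Big|\E\prod_{ij\in E(H)}\kappa_{ij}(x_i,x_j)\Big|,\qquad s_m(H)=m^{v(H)}p^{e(H)}t(H)^2 ,
\]
where the maximum is over copies of $H$ on $[n]$. For a single kernel, $s_m(H)$ is, up to constants, the squared mean of the signed count of $H$ on $m$ vertices divided by its variance under $Q$.

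\begin{theorem}\label{thm:kl}
Fix $\gamma\in(0,1)$ and let $r=\lceil8/\gamma\rceil$. Assume that
\begin{itemize}
\item[\textup{(C1)}] $\Prob(|\eta_k|>u)\le2\exp(-n^{1+\gamma}p\,u)$ for $k=1,2$ and $0\le u\le1$;
\item[\textup{(C2)}] for every fixed $k\ge 1$, we have $|\eta_k|\le n^{-\gamma}$ w.o.p.
\end{itemize}
Then for large $n$,
\[
\KL(P\|Q)\le C_\gamma\sum_{H\text{ connected},\ 3\le v(H)\le r}s_n(H)+\frac{C_\gamma}n .
\]
\end{theorem}

The proof is in Section~\ref{sec:post}. Some tail condition is necessary: a planted clique of size $n^{0.1}$ is detectable, yet it has $s_n(H)\to0$ for every fixed $H$.

\subsection{Estimates on interaction functions and subgraph densities}\label{sec:local}

\begin{theorem}\label{thm:lclocal}
Consider the RGG of Theorem~\ref{thm:lc}, with $N=d$ and $\delta=d^{-1/2}$.
\begin{itemize}
\item[\textup{(a)}] $\eta_k\prec\delta$ for each $k\ge1$. Also $\Prob(|\eta_k|>u)\le C\exp(-ud^{2/5})$ for $k=1,2$ and $0\le u\le1$.
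\item[\textup{(b)}] $t(\triangle)\asymp b^3\delta$ and $t(\wedge)=\Delta\prec\delta^2$.
\item[\textup{(c)}] If $H$ is connected with $v\ge4$ vertices, then $t(H)\prec\delta^{(v-1)/2}$. If $H$ is also a tree, then $t(H)\le d^{o(1)}\Delta\,\delta^{(v-3)/2}+\negl$.
\end{itemize}
\end{theorem}

For $\mu=N(0,\Sigma)$ we may take the points to be standard Gaussian and threshold $x^\top\Lambda y$. Here $\Lambda=\diag(\alpha_1\ge\alpha_2\ge\cdots)$ lists the eigenvalues of $\Sigma$, scaled so that $\tr\Lambda^2=1$. Put $\theta=\tr\Lambda^3=d_3^{-1/2}$ and $\delta=(\tr\Lambda^4)^{1/2}=d_4^{-1/2}$. Then $\delta^{3/2}\le\theta\le\delta$.

\begin{theorem}\label{thm:glocal}
Let $K_e(x,y)=\one\{x^\top\Lambda y\ge\tau_e\}$ with $p_e\in[2p/3,4p/3]$. Suppose that $N=1/\delta\ge n^{c}$.
\begin{itemize}
\item[\textup{(a)}] $\Prob(|\eta_k|>u)\le C\exp(-u\delta^{-1+o(1)})$ for each $k\ge1$ and $0\le u\le1$.
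\item[\textup{(b)}] $t(H)\lesssim(b^3\theta)^{e(H)/3}$ for every fixed $H$, and $t(H)\lesssim(b^2\delta)^{e(H)}$ if $H$ is a tree.
\item[\textup{(c)}] Suppose that all $p_e$ equal $p$. Then $t(\triangle)\asymp b^3\theta$. If also $p\le1/4$, then $t(\wedge)\asymp b^4\delta^2$.
\end{itemize}
\end{theorem}

These theorems are proved in Appendices~\ref{app:lc} and~\ref{app:g}.

\subsection{Completing the proofs}\label{sec:finish}

\begin{lemma}\label{lem:test}
Consider a single kernel of mean $p$ with $t(\triangle),t(\wedge)\to0$. Suppose that whenever $m\le n$ satisfies $s_m(\triangle)+s_m(\wedge)\le1$, we have $s_m(H)=O(1)$ for every fixed connected $H$. If $s_n(\triangle)+s_n(\wedge)\to\infty$, then $\TV(P,Q)\to1$.
\end{lemma}

\begin{proof}
Take the largest such $m$. Then $m\to\infty$ and $n/m\to\infty$, and some $H\in\{\triangle,\wedge\}$ has $s_m(H)\asymp1$. In particular $m^3p^{e(H)}\gtrsim1$. Let $\hat\chi=\chi/\sqrt q$, and let $T=m^{-3/2}\sum\prod_{e\in E(H)}\hat\chi_e$, summed over the copies of $H$ on $m$ given vertices. Then $\E_QT=0$, $\E_QT^2=O(1)$ and $|\E_PT|\asymp1$.

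To bound $\E_PT^2$, note that $\hat\chi^2=1+(1-q)q^{-1/2}\hat\chi$. There are $O(m^{6-u})$ pairs of copies sharing $u$ vertices. The product of such a pair expands over subsets of the shared edges. A subset with $j$ edges covering $w$ vertices contributes $O(p^{-j/2})$ times a product of $\hat\chi_e$ over a graph with at least $2(3-u)+w$ non-isolated vertices. By hypothesis, applied to each component, this product has mean $O(m^{-(3-u)-w/2})$. The total contribution to $\E_PT^2$ is therefore $O((m^wp^j)^{-1/2})$. This is $O(1)$, because $j\le w\,e(H)/3$.

Now sum $T$ over $\lfloor n/m\rfloor$ disjoint vertex sets. The summands are i.i.d.\ under both laws, so Chebyshev's inequality gives a consistent test.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lc}]
By Theorem~\ref{thm:lclocal}(b), $s_m(\triangle)\asymp(mh(p))^3/d$ and $s_m(\wedge)=(m^{3/2}p\Delta)^2$. Suppose that $m\le n$ and both are $O(1)$, so that $mp\lesssim d^{1/3}$. Let $H$ be connected with $v\ge4$ vertices. If $H$ has a cycle, then $e(H)\ge v$, and part (c) gives
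\[
s_m(H)\prec(mp)^v\delta^{v-1}\lesssim d^{1/2-v/6}\le d^{-1/6}.
\]
If $H$ is a tree, then $s_m(H)\le d^{o(1)}s_m(\wedge)(mp\delta)^{v-3}+\negl\prec d^{-1/6}$.

Lemma~\ref{lem:test} now gives the second assertion. In the setting of the first, $d^{2/5}\ge np\cdot n^{\epsilon/15}$, so part (a) implies (C1) and (C2) with $\gamma=\epsilon/20$. Theorem~\ref{thm:kl} then gives $\KL(P\|Q)\to0$. Finally, if $p\ge n^{-3/4+\epsilon}$ and $d\ge(np)^3$, then $n^{3/2}p\,d^{-1+o(1)}\to0$.
\end{proof}

For Gaussian points, a few large eigenvalues can violate (C1). We condition on them and treat them separately. Put
\[
a_m=(mpb^2)^3\theta^2,\qquad a_m'=m^3p^2b^8\delta^4 .
\]
The two conditions for undetectability in Theorem~\ref{thm:gauss} say that $a_n+a_n'\to0$.

\begin{lemma}\label{lem:top}
Suppose that $a_n+a_n'\to0$ and $np\ge n^{0.48}$. Let $U\in\R^{n\times\ell}$ hold the first $\ell=\lceil n^{1/100}\rceil$ coordinates of the points. Let $Q_U$ be the product measure with marginals $p_{ij}=\Prob(A_{ij}=1\mid U)$. Then $\max_{ij}|p_{ij}/p-1|\to0$ in probability, and $\TV(\E_UQ_U,Q)\to0$.
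\end{lemma}

This is a second moment calculation, given in Appendix~\ref{app:top}.

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
In both assertions $1/\delta\ge n^c$; in the first this follows from $a_n'\to0$. For connected $H$ with at least three vertices, Theorem~\ref{thm:glocal}(b) gives
\begin{equation}\label{eq:sg}
s_m(H)\lesssim a_m^{e(H)/3}\ \text{ if $H$ has a cycle},\qquad s_m(H)\lesssim(a_m')^{e(H)/2}\ \text{ if $H$ is a tree}.
\end{equation}
By part (c), $s_m(\triangle)\asymp a_m$, and $s_m(\wedge)\asymp a_m'$ when $p\le1/4$. When $p>1/4$, we have $a_m'\lesssim a_m^{4/3}/m$ because $\delta\le\theta^{2/3}$. The second assertion therefore follows from Lemma~\ref{lem:test}.

Now let $a_n+a_n'\to0$. If $np\le n^{0.48}$, then $\delta np\lesssim(np/\sqrt n)^{1/2}\le n^{-1/100}$. Part (a) gives (C1) and (C2) with $\gamma=1/1000$, and we conclude by Theorem~\ref{thm:kl} and \eqref{eq:sg}.

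If $np>n^{0.48}$, condition on $U$. Since $\theta\le(np)^{-3/2}$ and $\alpha_\ell\le(\theta/\ell)^{1/3}$,
\begin{equation}\label{eq:split}
\sigma^2:=\sum_{j\le\ell}\alpha_j^2\le\ell^{1/3}\theta^{2/3}=o(1),\qquad \sum_{j>\ell}\alpha_j^4\le\alpha_\ell\theta\le\frac{\ell^{-1/3}}{(np)^2}.
\end{equation}
Given $U$, the graph is generated by the remaining coordinates with edge-dependent thresholds. After normalization, its parameters satisfy $\theta'\lesssim\theta$, $\delta'\lesssim\delta$ and $\delta'np\lesssim n^{-1/600}$. By Lemma~\ref{lem:top}, all $p_{ij}$ lie in $[2p/3,4p/3]$ with probability $1-o(1)$. On that event, Theorems~\ref{thm:glocal} and~\ref{thm:kl} show that the conditional law is within $o(1)$ of $Q_U$ in total variation, uniformly in $U$. Lemma~\ref{lem:top} finishes the proof.
\end{proof}

\section{Analysis of posterior means}\label{sec:post}

This section proves Theorem~\ref{thm:kl}. For $V\subseteq[n]$, let $G_V$ be the induced subgraph. For a function $F$ of finitely many latent points, with $L^2$ norm $\|F\|$, define
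\[
\M_V(F)=\E\big[(\E[F\mid G_V])^2\big]\le\|F\|^2 .
\]
The trivial bound on the right amounts to revealing the latent points. We will use it only after $F$ has been made very small.

\subsection{Removing one vertex}

Fix $v\in S\subseteq V$ with $|S|=O(1)$, and put $S'=S\setminus\{v\}$ and $V'=V\setminus\{v\}$. Let $F=F(y,x_{S'})$ be polynomially bounded, where $y$ stands for $x_v$. Abbreviate $\kappa_i(y)=\kappa_{vi}(y,x_i)$, $\chi_i=\chi_{vi}$ and $q_i=q_{vi}$. A subscript $I\subseteq V'$ denotes the product over $i\in I$. Define
\[
F^I=\E_y[F\kappa_I],\qquad L_F=\E_y\Big[F\prod_{i\in V'}(1+\chi_i\kappa_i)\Big]=\sum_{I\subseteq V'}\chi_IF^I .
\]
Thus $F^I$ is a function of $x_{S'\cup I}$, and it involves $\ell(I)=|I\setminus S'|$ new points.

Let $\Q$ be the law under which $(x_{V'},G_{V'})$ follows the model and the edges at $v$ are drawn independently from $Q$. A bar denotes $\E_\Q[\,\cdot\mid G_V]$, and $Z=L_1$. By Bayes' rule, the law of $G_V$ under $P$ has density $\bar Z$ with respect to $\Q$, and $\E[F\mid G_V]=\bar L_F/\bar Z$.

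Since $|\kappa|\le2+\kappa$, condition (C2) implies that for $|J|=O(1)$,
\begin{equation}\label{eq:typ}
\E_y|\kappa_J|\le3^{|J|}\quad\text{w.o.p.}
\end{equation}
Also $|\kappa_i|\le2/q_i$. So for $J\subseteq S'$, Cauchy--Schwarz gives
\begin{equation}\label{eq:l1}
q_J\,\E\big[(\E_y|F\kappa_J|)^2\big]\le2^{|J|}\,\E\big[\E_yF^2\cdot\E_y|\kappa_J|\big]\le C\|F\|^2+\negl .
\end{equation}

The first lemma says that each new point gains a power of $n$, even after paying for the choice of its label.

\begin{lemma}\label{lem:contract}
If $|I|=O(1)$, then $n^{\ell(I)}q_I\|F^I\|^2\le Cn^{-\gamma\ell(I)/2}\|F\|^2+\negl$.
\end{lemma}

\begin{proof}
Let $J=I\cap S'$. Write $(F^I)^2$ as an integral over independent $y,y'$. Averaging over each new point produces a factor $\eta_2(y,y')$. By (C1), we have $nq_i|\eta_2(y,y')|\le n^{-\gamma/2}$ w.o.p. Hence
\begin{equation}\label{eq:cond}
n^{\ell(I)}q_{I\setminus J}\,\E\big[(F^I)^2\mid x_{S'}\big]\le n^{-\gamma\ell(I)/2}(\E_y|F\kappa_J|)^2+\negl .
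\end{equation}
Multiply by $q_J$ and apply \eqref{eq:l1}.
\end{proof}

The sum over all $I$ can be huge in $L^2$ because of rare pairs $y\approx y'$. We therefore bound its tail by a complex-analytic argument, after restricting the degree of $v$.

\begin{lemma}\label{lem:trunc}
For every fixed integer $r\ge1$, we can write $L_F=\sum_{\ell(I)\le r}\chi_IF^I+R_1+R_2$, where
\[
\E_\Q R_1^2\le Cn^{-\gamma r/4}\|F\|^2+\negl,\qquad \E_\Q|R_2|=\negl .
\]
\end{lemma}

\begin{proof}
Put $\rho=n^{\gamma/8}$, and let $\eta^i_1,\eta_2^i$ be the interaction functions of the kernel $\kappa_{vi}$. Let $\Omega_0$ be the set of $y$ with $|\eta_1^i(y)|\le1$ for all $i$. By (C1), its complement is negligible. Let $\mathcal E$ be the event that $v$ has degree at most $\rho np$. Under $\Q$, and under $P$ given $x_v=y\in\Omega_0$, the degree is a sum of independent Bernoulli variables with total mean at most $3np$. So $\mathcal E$ holds w.o.p.\ under both laws.

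Let $F_0=F\one\{y\in\Omega_0\}$ and $R_1=\one_{\mathcal E}\sum_{\ell(I)>r}\chi_IF_0^I$. This determines $R_2$. We have
\[
\E_\Q|L_{F-F_0}|\le\|F\|_\infty\,\mu(\Omega_0^c),\qquad \E_\Q\big[|L_{F_0}|\one_{\mathcal E^c}\big]\le\|F\|_\infty P(\mathcal E^c).
\]
The sums over $\ell(I)\le r$ have polynomially many terms, each polynomially bounded. It follows that $\E_\Q|R_2|$ is negligible.

To bound $R_1$, fix $x_{S'}$ and edges at $v$ for which $\mathcal E$ holds. Define the polynomial
\[
L(z)=\E_y\Big[f(y)\prod_{i\in V'\setminus S'}(1+z\chi_i\kappa_i)\Big],\qquad f=F_0\prod_{i\in S'}(1+\chi_i\kappa_i).
\]
Then $R_1$ is the sum of its coefficients of degree greater than $r$. By Cauchy--Schwarz and Parseval's identity, $R_1^2$ is at most $\rho^{-2r}$ times the average of $|L(z)|^2$ over the circle $|z|=\rho$. Averaging over the points outside $S'$ gives $\E|L(z)|^2\le\E_{y,y'}[|f(y)f(y')|\Psi]$, where
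\[
\Psi=\prod_{i\in V'\setminus S'}\Big(1+\rho|\chi_i|\big(|\eta_1^i(y)|+|\eta_1^i(y')|\big)+\rho^2\chi_i^2|\eta_2^i(y,y')|\Big).
\]
Let $u_i=\min\{1,|\eta_1^i(y)|+|\eta_1^i(y')|+|\eta_2^i(y,y')|\}$, and take $y,y'\in\Omega_0$, so that $|\eta_2^i|\le6/q_i$. A non-edge has $|\chi_i|=q_i$, and its factor is at most $\exp(8\rho^2q_iu_i)$. The factor of an edge is at most $\exp(\rho^2u_i)$; when $u_i=1$, this holds because the factor is polynomially bounded.

Thus $\Psi\le\exp(\sum_ic_iu_i)$ with $c_i\ge0$ and $\sum_ic_i\le C\rho^3np$. By (C1), $\E\exp(n^{1+\gamma}pu_i/6)\le7$. Jensen's inequality then gives $\E[\Psi^{n^{\gamma/2}};\Omega_0^2]\le7$, so $\E[\Psi\one\{\Psi>2\};\Omega_0^2]$ is negligible. Consequently
\[
\E|L(z)|^2\le2(\E_y|f|)^2+\negl .
\]
Finally, expand the product in $f$, average over $x_{S'}$ and the edges, and apply \eqref{eq:l1}.
\end{proof}

\begin{lemma}\label{lem:den}
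Under $\Q$, we have $\bar Z\ge1/2$ w.o.p.
\end{lemma}

\begin{proof}
We use Rosenthal's inequality for degenerate $U$-statistics \cite[Section 2]{GLZ00}. If the $\xi_i$ are independent and the functions $g_I(\xi_I)$, $|I|=k$, are centered in each variable, then for $m\ge2$,
\[
\E\Big|\sum_Ig_I\Big|^m\le C_{k,m}\sum_{|J|\le k}\E\Big(\sum_{I\supseteq J}\E[g_I^2\mid\xi_J]\Big)^{m/2}.
\]
Take $\xi_i=(x_i,\chi_i)$ and $g_I=\chi_I\E_y\kappa_I$, and write $Z_k=\sum_{|I|=k}g_I$. The inner sum is at most $Cn^{-\gamma/2}$ w.o.p. For $|J|=k$ this is (C2). For $|J|<k$ it follows from \eqref{eq:typ} and from \eqref{eq:cond} with $F=1$ and $S'=J$. Hence $\E_\Q|\bar Z_k|^m\le Cn^{k-\gamma m/4}$.

Lemma~\ref{lem:trunc}, with $S=\{v\}$ and $F=1$, gives $\bar Z=1+\sum_{k=1}^r\bar Z_k+\bar R_1+\bar R_2$. Since $r$ and $m$ may be arbitrarily large, Markov's inequality proves the claim.
\end{proof}

\begin{proposition}\label{prop:step}
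For every fixed $r$,
\begin{align}
\M_V(F)&\le4\sum_{\ell(I)\le r}q_I\,\M_{V'}(F^I)+Cn^{-\gamma r/4}\|F\|^2+\negl,\label{eq:step}\\
\E_\Q[\bar Z\log\bar Z]&\le4\sum_{1\le|I|\le r}q_I\,\M_{V'}(\E_y\kappa_I)+Cn^{-\gamma r/4}.\label{eq:root}
\end{align}
\end{proposition}

\begin{proof}
Let $B=\sum_{\ell(I)\le r}\chi_I\E[F^I\mid G_{V'}]+\bar R_1$, so that $\bar L_F=B+\bar R_2$. The $\chi_I$ are orthogonal under $\Q$, so
\[
\E_\Q B^2\le2\sum_{\ell(I)\le r}q_I\M_{V'}(F^I)+2\E_\Q R_1^2 .
\]
Put $\phi=\E[F\mid G_V]\one\{\bar Z\ge1/2\}$ and $a=\E_\Q[\phi\bar L_F]=\E_\Q[\phi^2\bar Z]$. Lemma~\ref{lem:den} gives $\M_V(F)\le a+\negl$. Since $\phi$ is polynomially bounded and $\E_\Q\phi^2\le2a$,
\[
a\le\sqrt{2a\,\E_\Q B^2}+\negl\le a/2+\E_\Q B^2+\negl .
\]
This proves \eqref{eq:step}.

For \eqref{eq:root}, take $S=\{v\}$, $F=1$, $\phi=\one\{\bar Z\ge1/2\}\log\bar Z$ and $a=\E_\Q[\phi(\bar Z-1)]$. The function $z\log z-z+1$ is at most $(z-1)\log z$, and at most $1$ on $[0,1]$. So the left side of \eqref{eq:root} is at most $a+\negl$. Again $\E_\Q\phi^2\le2a$, and $|\phi|\le n\log(Cn)$. Repeat the argument with the term $I=\emptyset$ removed from $B$.
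\end{proof}

\subsection{Iterating the recursion}

\begin{proof}[Proof of Theorem~\ref{thm:kl}]
By the chain rule, $\KL(P\|Q)$ is the sum over $m\le n$ of the left side of \eqref{eq:root}, taken with $V=[m]$ and $v=m$. Fix $m$. We apply \eqref{eq:root} and then expand the resulting terms repeatedly by \eqref{eq:step}.

Every term is described by a connected graph $H$ on a subset of $[m]$ containing $m$, together with a set $S\subseteq V(H)$ of \emph{active} vertices. The other vertices of $H$ have been removed, and every edge of $H$ has a removed endpoint. Up to a constant, the term equals
\[
p^{e(H)}\M_V(F_{H,S}),\qquad F_{H,S}=\E\Big[\prod_{ij\in E(H)}\kappa_{ij}(x_i,x_j)\,\Big|\,x_S\Big],
\]
where $V$ is the set of vertices not yet removed. To expand it, remove its smallest active vertex $v$. The summand indexed by $I$ adds the edges from $v$ to $I$ and has active set $(S\setminus\{v\})\cup I$. By induction from Lemma~\ref{lem:contract}, every term satisfies
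\begin{equation}\label{eq:mass}
n^{v(H)-1}p^{e(H)}\|F_{H,S}\|^2\le Cn^{-\gamma(v(H)-1)/2}.
\end{equation}

We stop expanding a term when $S=\emptyset$ or $v(H)>r$. Each step removes a vertex of $H$, so there are at most $r$ steps, and always $v(H)\le2r$. The number of terms with $v(H)=k$ is $O(n^{k-1})$. There are three kinds of contributions.
\begin{itemize}
\item If $S=\emptyset$, then $F_{H,S}$ is a constant and $\M_V(F_{H,S})\le t(H)^2$. These terms total at most $(C/n)\sum_Hs_n(H)$, summed over connected $H$ with $2\le v(H)\le r$. A single edge has $t(H)=0$.
\item If $v(H)>r$, use $\M_V(F)\le\|F\|^2$. By \eqref{eq:mass}, these terms total $O(n^{-\gamma r/2})$.
\item The errors in \eqref{eq:step} and \eqref{eq:root} total $O(n^{-\gamma r/4})$, again by \eqref{eq:mass}.
\end{itemize}
Since $\gamma r\ge8$, summing over $m$ completes the proof.
\end{proof}

\section{Concluding remarks}

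\paragraph{Comparison of proof techniques.}
Inequality \eqref{eq:root} is a truncated form of the KL expansion of \cite{MWX26}. In \cite{DMSWX26a}, the posterior means in that expansion are bounded by applying a transportation inequality to the whole Gram matrix and then using the strong log-concavity of its explicit density. This needs $d>n$ and a special prior. We apply the transportation principle to a single latent point (Lemma~\ref{lem:transport}), where a Poincar\'e inequality suffices, and let the recursion \eqref{eq:step} carry the estimate through the graph.

The closest later work is \cite{DMSWX26b}, which also rests on posterior analysis and controls Fourier and spherical-harmonic remainders on the sphere. Removing a vertex to study a posterior is the cavity method, which \cite{LMSY22} applied to RGGs of constant degree. That paper also used transport to estimate intersections of caps.

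\paragraph{Possible extensions.}
Theorem~\ref{thm:kl} makes no reference to inner products or monotonicity. For any model satisfying (C1) and (C2), it turns the failure of constant-degree tests into the failure of all tests. Hypercube models \cite{BB25} are natural candidates.

\paragraph{Remaining challenges.}
Our method needs the polynomial margin $n^\gamma$, which is why Theorem~\ref{thm:lc} assumes $d\ge n^\epsilon$. We allow arbitrary covariance only for Gaussian points. Our results also concern the graph alone; we do not address convergence of the full Gram matrix, which is the form in which \cite{BG18} posed its question.

\appendix

\section{Proof of Theorem~\ref{thm:lclocal}}\label{app:lc}

Here $N=d$, $\delta=d^{-1/2}$, $W(x,y)=\delta\langle x,y\rangle$ and $K=\one\{W\ge\tau\}$. Note that $1/p$ is polynomially bounded. For vectors and tensors, $|\cdot|$ is the Euclidean norm.

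\subsection{Concentration and transportation}

By Klartag's theorem \cite{Kla23}, $\Var_\mu f\le C\log d\cdot\E_\mu|\nabla f|^2$, and the same holds for $\mu^{\otimes k}$. We use two standard consequences.

First, if a set has measure at least $1/2$, then the distance to it exceeds $s$ with probability at most $C\exp(-cs/\sqrt{\log d})$ \cite{GM83}.

Second, $\|f-\E f\|_{L^m}\le C_m\sqrt{\log d}\,\|\nabla f\|_{L^m}$ for vector-valued $f$ and $m=2,4,8,\dots$. This follows by induction, applying the Poincar\'e inequality to $|f-\E f|^{m/2}$. Using it in one variable at a time, we find that if $f(x_1,\dots,x_k)$ is centered in each variable, then
\begin{equation}\label{eq:mixed}
\nabla_1\cdots\nabla_kf\prec a\quad\Longrightarrow\quad f\prec a .
\end{equation}

By Borell's lemma, seminorms of $y\sim\mu$ have exponential tails at the scale of their $L^2$ norm. Together, these facts give $W\prec1$ and $|x|^2/d=1+O_\prec(\delta)$.

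\begin{lemma}\label{lem:transport}
Uniformly over functions with $|g|\le d^{O(1)}$,
\[
\big|\E[g(y)\,y]\big|+\big|\E[g(y)(yy^\top-I)]\big|\le d^{o(1)}\E|g|+\negl .
\]
\end{lemma}

\begin{proof}
Let $u$ be a unit vector and $M$ a symmetric matrix with $|M|=1$. Then $\langle u,y\rangle\prec1$. Also $y^\top My-\tr M\prec1$, since its gradient is $2My\prec1$. Any $f\prec1$ satisfies $\E[gf]\le d^{o(1)}\E|g|+\negl$. Take the supremum over $u$ and $M$.
\end{proof}

In words, $O(\log d)$ bits of information about $y$ move its second moment matrix by only $d^{o(1)}$, whereas $|I|=\sqrt d$. This is a one-point version of the posterior mean bound of \cite{DMSWX26a}.

\subsection{A local limit theorem}

The next lemma is known for uniformly random directions \cite{EK08}, and its last step adapts the deconvolution argument of that paper. We need directions drawn from $\mu$ itself, a setting considered in Wasserstein distance in \cite{JLV20}.

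\begin{lemma}\label{lem:llt}
Fix $k$ and $A$. Given $x=(x_1,\dots,x_k)$, let $f_x$ be the density of $w=(W(x_i,y))_{i\le k}$ for $y\sim\mu$. Then w.o.p.\ over $x$,
\[
f_x(t)=(1+O(d^{-1/9}))\varphi(t)\qquad\text{for all }|t|\le A\sqrt{\log d}.
\]
\end{lemma}

\begin{proof}
We may assume that $A$ is large. Put $\rho=2A\sqrt{\log d}$ and $\sigma=d^{-1/8}$, and let $\varphi_s$ be the $N(0,sI_k)$ density.

\emph{An approximate Stein identity.} Fix $t$ and let $F(w)=\varphi_{\sigma^2}(t-w)$. For $j=1,2$ we have $|\nabla^jF|\le C(\sigma^{-1}\log d)^jF+\negl$. Let $m(x)=\E_yF+d^{-B}$, with $B$ a large constant. Since $\nabla_im=\delta\,\E_y[y\,\partial_iF]$, Lemma~\ref{lem:transport} shows that $\log m$ is $d^{-3/8+o(1)}$-Lipschitz. So $m$ is within a factor $2$ of its median $m_0$ w.o.p.

In the same way, the gradient of $\E_y\partial_jF$ is $O_\prec(d^{-1/4}m_0)$. Hence $\E_y\partial_jF=c_j+O_\prec(d^{-1/4}m_0)$ for constants $c_j\prec m_0/\sigma$. The vector $\zeta(x)=\E_y[yF]-\delta\sum_jc_jx_j$ then satisfies
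\[
\nabla_j\zeta=\delta\,\E_y[(yy^\top-I)\partial_jF]+\delta(\E_y\partial_jF-c_j)I\prec d^{-1/4}m_0 .
\]
Thus $\zeta-\E\zeta\prec d^{-1/4}m_0$. Lemma~\ref{lem:transport} also gives $|\E\zeta|\prec m_0$, and so $\langle x_i,\E\zeta\rangle\prec m_0$. Taking the inner product of $\zeta$ with $\delta x_i$ yields
\[
\E_y[w_iF-\partial_iF]\prec d^{-1/4}m_0 .
\]

\emph{The smoothed density.} Let $g=f_x*\varphi_{\sigma^2}$. The left side of the last display is the $i$th coordinate of $tg+(1+\sigma^2)\nabla g$. A union bound over a polynomially fine net gives, w.o.p.,
\[
|tg+(1+\sigma^2)\nabla g|\le d^{-1/5}(g+d^{-B})\qquad\text{for all }|t|\le\rho .
\]
For large $B$, the ratio $R=g/\varphi_{1+\sigma^2}$ therefore satisfies $|\nabla R|\le d^{-1/5}(R+1)$ on this ball. So $R+1$ is constant there up to a factor $1+O(d^{-1/6})$. By Chebyshev's inequality the ball has mass $1-o(1)$, whence $R=1+o(1)$. Since $g$ is log-concave, $g(t)\le Ce^{-\rho|t|/3}$ outside the ball, and the missing mass is in fact $O(1/d)$. We conclude that $g=(1+O(d^{-1/6}))\varphi$ on the ball.

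\emph{Deconvolution.} Let $s=\sigma\log d$. The smoothing kernel is negligible beyond distance $s$. Within the ball, $\varphi$ varies by a factor $1+O(d^{-1/9})$ over distances $O(s)$. Fix $|t|\le\rho-1$. Each of the $2^k$ balls of radius $s$ centered at $t+\{\pm2s\}^k$ contains a point where $f_x\ge(1-O(d^{-1/9}))\varphi(t)$. The convex hull of these points contains $t$, so log-concavity gives the same lower bound for $f_x(t)$.

Now suppose that $|t|\le\rho-2$ and $f_x(t)=e^\beta\varphi(t)$. For $|u|\le s$,
\[
f_x(t+u)\ge\sqrt{f_x(t)f_x(t+2u)}\ge e^{\beta/2}(1-O(d^{-1/9}))\varphi(t).
\]
Averaging over $u$ and comparing with $g(t)$ gives $\beta\le Cd^{-1/9}$.
\end{proof}

By log-concavity, the mass of $f_x$ outside the ball in Lemma~\ref{lem:llt} is smaller than any given power of $1/d$ once $A$ is large. The case $k=1$ therefore gives $\tau=O(\sqrt{\log d})$ and $p=(1+o(1))\bar\Phi(\tau)$, as well as
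\begin{equation}\label{eq:b}
b_0:=\varphi(\tau)/p\asymp b,\qquad \E[\kappa W]=(1+o(1))b_0 .
\end{equation}

\subsection{Interaction functions}

\begin{lemma}\label{lem:eta}
Let $g$ be polynomially bounded with $g(y)\prec a$, where $a\ge d^{-O(1)}$. For every fixed $k\ge1$,
\[
\E_y\Big[g(y)\prod_{i=1}^k\kappa(y,x_i)\Big]\prec a\,\delta^{\max(k,2)/2}.
\]
Moreover $\eta_2(x_1,x_2)=b_0^2\delta\,W(x_1,x_2)+O_\prec(\delta d^{-1/9})$.
\end{lemma}

\begin{proof}
Replace $\one\{W\ge\tau\}$ by $\psi(W)$, where $\psi$ is smooth and nondecreasing, $\E\psi(W)=p$, $\psi'\le Cd^B$, and $\psi$ equals the step function outside $[\tau-d^{-B},\tau+d^{-B}]$. By Lemma~\ref{lem:llt}, this changes the quantities in question by $O_\prec(d^{-B+C})$ with $C$ independent of $B$. So it suffices to treat the smooth kernel for large $B$. Write $\psi_i'=\psi'(W(x_i,y))$. By Lemma~\ref{lem:llt}, w.o.p.,
\begin{equation}\label{eq:slice}
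p^{-j}\,\E_y[\psi_1'\cdots\psi_j']=(1+O(d^{-1/9}))b_0^j .
\end{equation}

The function $\eta_1$ has mean zero. Its gradient $(\delta/p)\E_y[y\psi_1']$ is $O_\prec(\delta)$ by Lemma~\ref{lem:transport} and \eqref{eq:slice}. Hence $\eta_1\prec\delta$.

Write $\kappa(y,x)=\kappa^\circ(y,x)+\eta_1(y)$, and let $f_j=\E_y[g\prod_{i\le j}\kappa^\circ(y,x_i)]$. This function is centered in each variable, and
\[
\nabla_1\cdots\nabla_jf_j=(\delta/p)^j\,\E_y[g\,\psi_1'\cdots\psi_j'\,y^{\otimes j}] .
\]
The squared norm of this tensor is a double integral containing $g(y)g(y')\langle y,y'\rangle^j\prec a^2\delta^{-j}$. The exceptional pairs $(y,y')$ contribute negligibly because $\psi'$ is polynomially bounded. So \eqref{eq:slice} and \eqref{eq:mixed} give $f_j\prec a\delta^{j/2}$. For $j=1$, Lemma~\ref{lem:transport} improves this to $a\delta$. Now expand the product of the $\kappa(y,x_i)$ and absorb each factor $\eta_1(y)\prec\delta$ into $g$. This proves the first claim.

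With $g=1$, the same expansion gives $\eta_2=f_2+O_\prec(\delta^2)$. By Lemma~\ref{lem:transport} and \eqref{eq:slice},
\[
\nabla_1\nabla_2f_2-b_0^2\delta^2I\prec\delta^2+\delta^2d^{-1/9}|I|\lesssim\delta d^{-1/9}.
\]
Apply \eqref{eq:mixed} to $f_2-b_0^2\delta^2\langle x_1,x_2\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lclocal}]
\emph{Part (a).} The first claim is contained in Lemma~\ref{lem:eta}. For the second, let $k\in\{1,2\}$ and $\pi_k(x;t)=p^{-k}\Prob_y(\min_iW(x_i,y)\ge t)$. Both $\eta_1$ and $\eta_2$ are signed sums of at most three terms $\pi_k(x;\tau)-1$, so it suffices to bound these.

Let $\mathcal G$ be the set of $x$ for which Lemma~\ref{lem:llt} holds with a large $A$ and $|\pi_k(x;\tau)-1|\le d^{-0.45}$. This set has measure at least $1/2$. For $x'\in\mathcal G$ and $|t-\tau|\le1/\log d$,
\[
|\pi_k(x';t)-\pi_k(x';\tau)|\le|t-\tau|\log d+1/d .
\]
If $|x-x'|\le s$, then $|W(x_i,y)-W(x_i',y)|\le s\delta\log^2d$ outside a negligible set of $y$. Therefore
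\[
|\pi_k(x;\tau)-1|\le2d^{-0.45}+s\delta\log^3d\qquad\text{whenever } s\delta\log^3d\le1 .
\]
For $d^{-2/5}\le u\le1$, take $s=u/(6\delta\log^3d)$ and use the tail bound on the distance to $\mathcal G$. For smaller $u$ the claim is trivial.

\emph{Part (b).} We have $t(\wedge)=\E\eta_1^2=\Delta\prec\delta^2$. Since $\E|\kappa|\le2$, Lemma~\ref{lem:eta} and \eqref{eq:b} give $\E[\kappa\,\eta_2]=(1+o(1))b_0^3\delta$. This is $t(\triangle)$.

\emph{Part (c).} Build a set $J$ of vertices by starting from any vertex and repeatedly adding a vertex at distance exactly two from the current set. The final set is independent, and the edges meeting it form a connected spanning subgraph. Thus $\sum_{j\in J}\deg(j)\ge v-1$. (A related device is used in \cite{BB24}.) Integrating out $J$ produces $\prod_{j\in J}\eta_{\deg(j)}\prec\delta^{(v-1)/2}$. The product of $|\kappa|$ over the remaining edges has mean $O(1)$, as one sees by integrating out one vertex at a time with \eqref{eq:typ}. This proves the first bound.

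If $H$ is a tree, integrate out two leaves, and let $u_0,\dots,u_j$ be the path between their neighbors, where $j\ge0$. Integrating out the other branches at $u_i$, with $e_i$ edges in total, gives a function $g_i(x_{u_i})$. Induction with the case $k=1$ of Lemma~\ref{lem:eta} shows that $g_i\prec\delta^{e_i}$. Viewing $\kappa$ as an integral operator and the $g_i$ as multiplication operators on $L^2(\mu)$,
\[
t(H)=|\langle\eta_1,\,g_0\kappa g_1\cdots\kappa g_j\,\eta_1\rangle| .
\]
At negligible cost we may truncate each $g_i$ at $d^{o(1)}\delta^{e_i}$. We also have $\|\kappa\|_{\rm op}^4\le\E\eta_2^2\prec\delta^2$, $\|\eta_1\|^2=\Delta$ and $j+\sum_ie_i=v-3$. The second bound follows.
\end{proof}

\section{Proofs for Gaussian points}

\subsection{Proof of Theorem~\ref{thm:glocal}}\label{app:g}

Here $N=1/\delta$, and $\alpha_1^2\le\delta$. Fix $H$ and put $W_{ij}=x_i^\top\Lambda x_j$. For $\xi\in\R^{E(H)}$, let $\Xi$ be the adjacency matrix of $H$ weighted by $\xi$. The characteristic function of $(W_e)_{e\in E(H)}$ is $\prod_j\det(I-\mathrm i\alpha_j\Xi)^{-1/2}$. Its modulus is at most
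\[
\prod_j(1+2\alpha_j^2|\xi|^2)^{-1/4}\le(1+2\delta|\xi|^2)^{-1/(4\delta)},
\]
so its integral over $|\xi|>\log N$ is negligible. For $|\xi|\le\log N$, it equals
\[
\exp\Big(-\frac{|\xi|^2}2+\sum_{k\ge3}\frac{\mathrm i^k}{2k}\tr\Lambda^k\,\tr\Xi^k\Big).
\]
Since $\tr\Lambda^k\le\delta^{(k-2)/2}$, we can expand the exponential of the sum to a large fixed order and invert the Fourier transform. For any fixed $A$, this expresses the joint density, with uniform error $O(N^{-A})$, as a finite linear combination of terms
\begin{equation}\label{eq:edgeworth}
\prod_i\tr\Lambda^{k_i}\prod_{e\in E(H)}\mathrm{He}_{m_e}(w_e)\varphi(w_e).
\end{equation}
Here $\mathrm{He}_m$ is the Hermite polynomial. The terms are indexed by collections of closed walks in $H$ of lengths $k_i\ge3$, and $m_e$ counts the traversals of $e$. The coefficients do not depend on $\Lambda$, and the empty collection has coefficient one. As $W_e\prec1$, the expansion may be integrated against polynomially bounded functions.

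On a single edge, all closed walks have even length. Hence $|\tau_e|\lesssim b$ and $\bar\Phi(\tau_e)/p_e=1+O(b^4\delta^2)$. The integral of $\one\{w\ge\tau_e\}/p_e-1$ against $\mathrm{He}_m\varphi$ is therefore $O(b^4\delta^2)$ for $m=0$. For $m\ge1$, it is $\mathrm{He}_{m-1}(\tau_e)\varphi(\tau_e)/p_e=O(b^m)$. So a term \eqref{eq:edgeworth} with $z$ untraversed edges contributes
\[
O\Big((b^4\delta^2)^z\prod_ib^{k_i}\tr\Lambda^{k_i}\Big).
\]

\emph{Part (b).} In general, use $\tr\Lambda^k\le\theta^{k/3}$ and $z+\sum_ik_i\ge e(H)$. In a tree, every closed walk traverses each edge an even number of times. So $k_i\ge4$, $\tr\Lambda^{k_i}\le\delta^{k_i/2}$ and $2z+\sum_ik_i\ge2e(H)$.

\emph{Part (c).} For the triangle, the collections consisting of one walk of length three contribute $\theta(\varphi(\tau)/p)^3\asymp b^3\theta$. All other terms are $O_\prec(\delta^{1/2}\theta)$, because $\tr\Lambda^k\le\alpha_1^{k-3}\theta$. For the wedge, $\eta_1(x)=\bar\Phi(\tau/|\Lambda x|)/p-1$, where $|\Lambda x|^2=1+O_\prec(\delta)$ has variance $2\delta^2$. Taylor expansion gives
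\[
t(\wedge)=\Var\eta_1=\tfrac12\big(\tau\varphi(\tau)/p\big)^2\delta^2+O_\prec(\delta^3),
\]
and $\tau\asymp b$ when $p\le1/4$.

\emph{Part (a).} Given $x_1,\dots,x_k$, the vector $(x_i^\top\Lambda y)_i$ is Gaussian with covariance $\Gamma=(x_i^\top\Lambda^2x_j)$. The Hanson--Wright inequality gives $\Prob(\|\Gamma-I\|>s)\le Ce^{-cs/\delta}$. Suppose that $\|\Gamma-I\|\le s\le1/\log^2N$. Then the density of this vector is $(1+O(s\log N))\varphi$ on any ball of radius $O(\sqrt{\log N})$, so $|\eta_k|\lesssim s\log N+b^4\delta^2$. Take $s=u/\log^2N$ for $u\ge\delta$; smaller $u$ is trivial.\qed

\subsection{Proof of Lemma~\ref{lem:top}}\label{app:top}

Here $N=n$. Let $\Lambda_0=\diag(\alpha_1,\dots,\alpha_\ell)$, and let $u_i$ be the rows of $U$. With $\sigma$ as in \eqref{eq:split}, put
\[
w_{ij}=u_i^\top\Lambda_0u_j,\qquad e_i=u_i^\top\Lambda_0^2u_i-\sigma^2,\qquad \omega=\frac{n^{1/100}}{\sqrt{np}} .
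\]
Then $\sigma\le n^{-1/200}\omega$, $\omega\le n^{-0.23}$ and $p\omega^2=n^{-0.98}$.

We have $p_{ij}=p(1+g(w_{ij}))$ for a function $g$ with $\E g(w_{12})=0$. Apply \eqref{eq:edgeworth} for a single edge to the remaining coordinates, and expand in the threshold. This gives
\begin{equation}\label{eq:g}
g(w)=c_1w+c_2(w^2-\sigma^2)+O_\prec(\omega^3)\quad\text{for }|w|\le\omega,\qquad |c_j|\lesssim b^j ,
\end{equation}
where the constant term is determined by $\E g(w_{12})=0$.

Let $\mathcal U$ be the event that all $|w_{ij}|\le\omega$, all $|e_i|\le\sigma^2\log^2n$, and
\[
\|U\|_{\rm op}\le2\sqrt n,\qquad \sum_ie_i^2\le4n\delta^2,\qquad \Big|\sum_{i\ne j}w_{ij}^2-n(n-1)\sigma^2\Big|\le n^{5/3}\sigma^2 .
\]
Gaussian tail bounds and Chebyshev's inequality give $\Prob(\mathcal U)\to1$. With \eqref{eq:g}, this proves the first claim. For the second, let primes denote an independent copy of $U$. By the second moment method applied to the mixture conditioned on $\mathcal U$, it suffices to show that
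\begin{equation}\label{eq:second}
\E\Big[\one_{\mathcal U}\one_{\mathcal U'}\prod_{i<j}\big(1+q\,g(w_{ij})g(w_{ij}')\big)\Big]\le1+o(1).
\end{equation}

Let $\lambda=qc_1^2$ and $\lambda_2=qc_2^2$. By \eqref{eq:split}, $n^2\lambda^2\sigma^4\lesssim a_n^{2/3}\ell^{2/3}$. Write the product in \eqref{eq:second} as $e^{T+R}$, where $R=\sum_{i<j}r_{ij}$ and
\begin{align*}
T&=\lambda\sum_{i<j}w_{ij}w_{ij}'+(n-1)\lambda_2\sum_ie_ie_i'-\binom n2\frac{\lambda^2\sigma^4}2,\\
r_{ij}&=\log\big(1+q\,g(w_{ij})g(w_{ij}')\big)-\lambda w_{ij}w_{ij}'-\lambda_2(e_ie_i'+e_je_j')+\frac{\lambda^2\sigma^4}2 .
\end{align*}

\emph{The remainder $R$.} Redefine $r_{ij}=0$ if any of the six variables in it violates its individual bound in $\mathcal U$. This does not affect \eqref{eq:second}. Given $u_1,u_1'$ that obey their bounds, the truncation of $r_{12}$ has negligible probability. Also $\E[g(w_{12})\mid u_1]=c_2e_1+O_\prec(\omega^3)$ and $\E g(w_{12})^2=c_1^2\sigma^2+O_\prec(\omega^3)$. Expanding the logarithm to second order gives, up to factors $n^{o(1)}$, the deterministic bounds
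\[
|r_{12}|\le p\omega^3,\qquad \big|\E[r_{12}\mid u_1,u_1']\big|\le p\omega^5+p^2\omega^4,\qquad |\E r_{12}|\le p^2\omega^5 .
\]
These quantities are thus at most $n^{-1.2}$, $n^{-1.6}$ and $n^{-2.1}$, respectively. In particular $\E R=o(1)$.

In the Hoeffding decomposition of $R$, the linear part is subgaussian with variance proxy $O(n^{-0.2})$, by Hoeffding's inequality. For the degenerate part we use \cite[Proposition 2.3]{AG93}: a degenerate $U$-statistic of order two with kernel bounded by $M$ exceeds $snM$ in absolute value with probability at most $Ce^{-cs}$. Here $nM=O(n^{-0.2})$. Since $\ell\ll n^{0.1}$, we obtain $\E e^{(\ell+1)R}=O(1)$, and so $\|e^R\|_{L^{\ell+1}}\le1+o(1)$.

\emph{The main term $T$.} Let $\beta=1+1/\ell$ and fix $U'\in\mathcal U'$. Let $W'=(w_{ij}')$, with zero diagonal, and $E'=\diag(e_i')$. If $v_j$ are the columns of $U$, then
\[
\beta T=\frac12\sum_{j\le\ell}(v_j^\top M_jv_j-\tr M_j)-\beta\binom n2\frac{\lambda^2\sigma^4}2,\qquad M_j=\beta\lambda\alpha_jW'+2\beta(n-1)\lambda_2\alpha_j^2E' .
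\]
The squared Frobenius norms of the diagonal parts of the $M_j$ sum to $O(a_n')$. Also $\tr|W'|^3\le8\|U'\|_{\rm op}^6\theta\lesssim n^3\theta$. Hence $\sum_j\tr|M_j|^3\lesssim a_n+(a_n')^{3/2}\to0$.

For $\|M\|_{\rm op}\le1/2$ and standard Gaussian $v$, we have $\log\E e^{(v^\top Mv-\tr M)/2}=\frac14\tr M^2+O(\tr|M|^3)$. Therefore
\[
\log\E_Ue^{\beta T}=\frac{\beta^2\lambda^2\sigma^2}4\tr W'^2-\beta\binom n2\frac{\lambda^2\sigma^4}2+o(1)=O\big((\ell^{-1}+n^{-1/3})\ell^{2/3}\big)+o(1)=o(1).
\]
H\"older's inequality with exponents $\beta$ and $\ell+1$ now gives \eqref{eq:second}.\qed

\end{document}
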